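# Minimax experimental design for linear, possibly misspecified regressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Experimenters often know the regressors of all $N$ units in a population but can measure the outcomes of only $n$. Classical optimal design selects these units under a linear model. When the outcomes are arbitrary, the best attainable precision for the $J$ population least squares coefficients has remained open, and the known rate-optimal guarantees for unbiased procedures require $n$ to exceed $J$ by a logarithmic factor. We determine the worst-case minimax risk exactly. For every regressor matrix $X$ and every $J\le n<N$, we construct a design and an exactly unbiased linear estimator whose mean squared error, for all outcomes, is at most
$$\frac{N-n}{(N-J)(n-J+1)}\,\operatorname{tr}\{(X^\top X)^{-1}\}$$
times the population residual sum of squares. The constant is optimal for every $(N,n,J)$, even among sequential designs and nonlinear, biased estimators. For prediction, $J-1+\lceil J/\epsilon\rceil$ outcomes suffice for an unbiased fit with expected loss within a factor $1+\epsilon$ of the optimum. The construction applies restricted least squares to a saturated regression. Its restrictions involve only nuisance coefficients and cause no bias even when they are false, so we are free to choose them against the worst case. We also give a polynomial-time version and an extension to infinite populations.

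## 1. Introduction

### 1.1 Experimental design with arbitrary outcomes

In surveys, response surface studies and active learning, regressors are cheap and outcomes are costly. The experimenter must decide which $n$ of $N$ units to measure in order to fit a regression with $J$ coefficients. Classical optimal design makes this decision under a linear model with uncorrelated, homoskedastic errors, and its sensitivity to that model has long been recognized (Box and Draper 1959). The *design-based* alternative treats the outcomes as arbitrary fixed numbers, targets the least squares coefficients of the whole population, and draws its guarantees from the random selection of units.

Without regressors, simple random sampling with the sample mean is minimax (Bickel and Lehmann 1981). Recent work develops design-based minimax theory for means and treatment effects (Aronow and Lopatto 2026; Kandiros et al. 2026; Sudijono et al. 2026). The theory for regression is less complete. Dereziński and Warmuth (2018) showed that volume sampling makes least squares unbiased and obtained a sharp loss bound at $n=J$. Larger volume samples, however, can retain a constant relative error (Dereziński et al. 2018).

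Dereziński et al. (2019) formulated the general question as *minimax experimental design*. With $\phi=\operatorname{tr}\{(X^\top X)^{-1}\}$, they bounded the minimax risk by $O(\phi/n)$ once $n$ exceeds a multiple of $J\log N$, and gave examples with risk close to $\phi/n$. For prediction, Dereziński et al. (2022) reduced $J\log N$ to $J\log J$. This line of work leaves two questions open. Is the logarithmic oversampling needed for unbiased estimation? What is the minimax risk at a given sample size?

Biased estimators avoid the logarithm (Chen and Price 2019; Dolbeault and Cohen 2022; Chkifa and Dolbeault 2024). Their guarantees either require $n$ to be a large multiple of $J$ or deteriorate quadratically in $J/(n-J+1)$. Debiasing them with a second sample is possible, but it splits the budget and compounds the constants. Table 1 compares the sample sizes.

**Table 1.** Sample sizes sufficient for a loss within a factor $1+\epsilon$ of the optimum.

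| Source | Sample size | Unbiased | Guarantee |
|---|---|---|---|
| Dereziński and Warmuth (2018) | $J\lceil J/\epsilon\rceil$ | yes | in expectation |
| Chen and Price (2019) | $O(J/\epsilon)$ | no | in probability |
| Dereziński et al. (2019) | $O(J\log N+J/\epsilon)$ | yes | in expectation |
| Dereziński et al. (2022) | $O(J\log J+J/\epsilon)$ | yes | in expectation |
| Corollary 1 | $J-1+\lceil J/\epsilon\rceil$ | yes | in expectation |

We answer both questions with a construction that has a parallel in Zhao and Ding (2023). Studying covariate adjustment in multi-armed experiments, they viewed restricted least squares (RLS) as a numeric device. They showed that a restriction on the nuisance coefficients alone preserves consistency whether it is true or not, so that its choice affects only efficiency. A similar principle holds for the selection of units. We saturate the regression with artificial regressors, restrict only their coefficients, and sample the units from a matching determinantal design. Our first result is that the estimator is then *exactly* unbiased for every choice of the artificial regressors.

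We next use this freedom. Each choice gives a small average error against a corresponding distribution of residuals, and a suitable mixture of choices gives the same error against every residual vector. A matching lower bound identifies the worst-case minimax risk for all $(N,n,J)$. This is our second and main result. Our third result makes the construction polynomial-time and carries it to random-design regression, function approximation and Monte Carlo integration.

Several ingredients come from earlier work. The designs are the fixed-size extended L-ensembles of Tremblay et al. (2023). The average-error calculation parallels those of Guruswami and Sinop (2012) and Belhadji et al. (2020), whose sampling laws depend on the matrix or kernel being approximated. The duality between worst-case outcomes and a covariance matrix appears, for linear estimators under a given design, in Chen et al. (2020). What is new, to our knowledge, is a single unbiased procedure, chosen without knowledge of the outcomes, that attains the optimal constant for all of them.

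### 1.2 Notation and definitions

Write $[N]=\{1,\dots,N\}$, $I_k$ for the identity matrix, and $1_k$ for the vector of ones. For a matrix $F$, let $F_S$ collect the rows in $S$, and let $F_{ST}$ collect the rows in $S$ and columns in $T$. We use $\|\cdot\|$ for the Euclidean and Frobenius norms, and $\preceq$ for the positive semi-definite order. The letter $S$ always denotes a subset of $[N]$ of size $n$. An empty determinant equals one.

## 2. Design-based estimation of regression coefficients

### 2.1 Population and estimands

Consider $N$ units with a known $N\times J$ regressor matrix $X$ of rank $J$ and an unknown, fixed outcome vector $Y\in\mathbb R^N$. Assume $1\le J\le n<N$. Define
$$\beta=(X^\top X)^{-1}X^\top Y,\qquad H=X(X^\top X)^{-1}X^\top,\qquad \mathrm{RSS}=\|Y-X\beta\|^2 .$$
The estimand is $\tau=C\beta$, where $C\ne0$ is a given matrix with $J$ columns and at most $J$ rows. Our results involve
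$$\phi=\operatorname{tr}\{C(X^\top X)^{-1}C^\top\},\qquad \kappa=\frac{N-n}{(N-J)(n-J+1)} .$$

**Example 1 (coefficients).** With $C=I_J$, the loss is $\|\hat\beta-\beta\|^2$ and $\phi=\operatorname{tr}\{(X^\top X)^{-1}\}$.

**Example 2 (prediction).** With $C=(X^\top X)^{1/2}$, the loss is $\|Y-X\hat\beta\|^2-\mathrm{RSS}$ and $\phi=J$.

**Example 3 (population mean).** If $X$ contains an intercept and $C=N^{-1}1_N^\top X$, then $\tau$ is the mean of $Y$ and $\phi=1/N$.

### 2.2 Strategies and minimax risk

**Definition 1.** A *strategy* observes at most $n$ outcomes and returns an estimate $\hat\tau$. It may randomize, and it may choose each unit in light of the outcomes already seen. Its *risk* is the smallest $r\geq 0$ such that
$$E\|\hat\tau-\tau\|^2\le r\cdot\mathrm{RSS}\qquad\text{for all }Y\in\mathbb R^N,$$
and is infinite if no such $r$ exists.

**Definition 2.** A *linear strategy* draws a pair $(S,L)$ from a finitely supported distribution that does not depend on $Y$, and returns $\hat\tau=LY$. Here $LX=C$, and the columns of $L$ outside $S$ are zero. The strategy is *unbiased* if $E(\hat\tau)=\tau$ for all $Y$.

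Let $R_n(X,C)$ be the infimum of the risk over all strategies, and let $R_n^{\mathrm u}(X,C)$ be the infimum over unbiased linear strategies. Then $R_n\le R_n^{\mathrm u}$.

## 3. Restricted least squares with a working covariance

### 3.1 Saturated regression and design

Call an $N\times N$ matrix $\Sigma\succeq0$ a *working covariance* if $\Sigma X=0$, $\operatorname{rank}(\Sigma)=N-J$ and $\operatorname{tr}(\Sigma)=1$. Write $\Sigma=WW^\top$, where $W$ has $N-J$ columns. Then $W^\top X=0$ and $(X,W)$ is nonsingular, so every outcome vector satisfies the *saturated regression*
$$Y=X\beta+W\gamma \tag{1}$$
for a unique $\gamma$. Equation (1) is an identity, and its first coefficient is the same $\beta$ for every $\Sigma$.

**Definition 3 (RLS).** If $X_S$ has rank $J$, let
$$(\hat\beta_S,\hat\gamma_S)=\operatorname*{argmin}_{b,g}\ \|g\|^2\qquad\text{subject to}\quad X_Sb+W_Sg=Y_S .$$

Put $V=\Sigma+H$, which is positive definite, and $G_S=X_S^\top V_{SS}^{-1}X_S$.

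**Definition 4 ($\Sigma$-design).** Draw $S$ with probability proportional to $w(S)=\det(V_{SS})\det(G_S)$.

The weight $w(S)$ is positive exactly when $X_S$ has rank $J$. For $T\subseteq[N-J]$ of size $n-J$, let $w(S,T)=\det(X_S,W_{ST})^2$. When $w(S,T)>0$, let $\hat\beta_{S,T}$ be the coefficient of $X$ from fitting (1) to the sample under the working restriction
$$\gamma_l=0\qquad\text{for all }l\notin T. \tag{2}$$
Lemma 1 below gives two numeric forms of the RLS estimator.

**Lemma 1.** Assume that $X_S$ has rank $J$.

(i) $\hat\beta_S=G_S^{-1}X_S^\top V_{SS}^{-1}Y_S$. Writing $\hat\beta_S=A_SY$, we have $A_SX=I_J$ and
$$\Omega_S(\Sigma):=A_S\Sigma A_S^\top=G_S^{-1}-(X^\top X)^{-1}.$$

(ii) $w(S)=\sum_Tw(S,T)$, and $\hat\beta_S$ is the average of the $\hat\beta_{S,T}$ with weights $w(S,T)/w(S)$.

By part (i), $\hat\beta_S$ is a generalized least squares estimator, and $\Omega_S(\Sigma)$ would be the covariance of $\hat\beta_S-\beta$ if the population residuals were random with covariance $\Sigma$. Part (ii), a relative of the formula of Ben-Tal and Teboulle (1990), expresses it as an average of fits that restrict $\gamma$ and leave $\beta$ free. These restrictions play the role of the correlation-only restrictions of Zhao and Ding (2023).

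**Example 4.** For $\Sigma_0=(I_N-H)/(N-J)$, the estimator is ordinary least squares and $w(S)\propto\det(X_S^\top X_S)$, which is volume sampling. Moreover,
$$\Omega_S(\Sigma_0)=\frac{(X_S^\top X_S)^{-1}-(X^\top X)^{-1}}{N-J}. \tag{3}$$

### 3.2 Design-based properties

**Theorem 1.** Let $\Sigma$ be any working covariance. Under the $\Sigma$-design,

(i) $E(\hat\beta_S)=\beta$ for all $Y\in\mathbb R^N$;

(ii) $E\{\Omega_S(\Sigma)\}\preceq\kappa\,(X^\top X)^{-1}$.

Theorem 1(i) holds however badly $\Sigma$ and the restrictions (2) describe the outcomes. Theorem 1(ii) bounds the error only on average over residuals with covariance $\Sigma$, but the bound is the same for every $\Sigma$. We can therefore randomize over $\Sigma$ to protect against all residuals without creating bias.

## 4. The minimax risk

### 4.1 An unbiased strategy for arbitrary outcomes

**Theorem 2.** For every $X$, $C$ and $J\le n<N$, there is an unbiased linear strategy such that
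$$E\|\hat\tau-\tau\|^2\le\frac{N-n}{(N-J)(n-J+1)}\,\phi\cdot\mathrm{RSS}\qquad\text{for all }Y\in\mathbb R^N .$$

Theorem 2 needs no condition on the leverages or the outcomes. Under a linear model with uncorrelated errors of variance $\sigma^2$, volume sampling is known to satisfy the same bound with $\sigma^2$ in place of $\mathrm{RSS}/(N-J)$ (Avron and Boutsidis 2013; Dereziński and Warmuth 2018). A suitable design thus delivers the model-based guarantee without the model. Examples 2 and 3 give the following special cases.

**Corollary 1.** (i) There is an unbiased linear strategy for $\beta$ with
$$E\|Y-X\hat\beta\|^2\le(1+\kappa J)\,\mathrm{RSS}\le\frac{n+1}{n-J+1}\,\mathrm{RSS}.$$
Hence $J-1+\lceil J/\epsilon\rceil$ outcomes suffice for the factor $1+\epsilon$.

(ii) If $X$ contains an intercept, there is an unbiased linear strategy for the population mean with variance at most
$$\Big(1-\frac nN\Big)\frac{1}{n-J+1}\cdot\frac{\mathrm{RSS}}{N-J}.$$

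Part (i) recovers the factor $J+1$ of Dereziński and Warmuth (2018) at $n=J$, and gives the factor $2$ at $n=2J-1$. Part (ii) is the variance formula for simple random sampling, with the residual mean square in place of the population variance and one observation charged for each covariate.

**Remark 1.** Dereziński et al. (2019) also allow random outcomes with finite second moments, independent of the design. With $\beta^*=E(\beta)$ and $C=I_J$, conditional unbiasedness and $\mathrm{RSS}\le\|Y-X\beta^*\|^2$ give
$$E\|\hat\beta-\beta^*\|^2-E\|\beta-\beta^*\|^2\le\kappa\phi\,E\|Y-X\beta^*\|^2 .$$
Theorem 2 therefore covers their criterion. So do the lower bounds below, because fixed outcomes are a special case.

### 4.2 Optimality

We first give a Gauss–Markov theorem for the joint choice of design and estimator.

**Theorem 3.** If $C$ is nonsingular, then
$$R_n(X,C)=\sup_\Sigma\ \min_{S:\ \operatorname{rank}(X_S)=J}\operatorname{tr}\{C\,\Omega_S(\Sigma)\,C^\top\},$$
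where the supremum is over working covariances. A linear strategy attains this risk.

Sequential sampling and nonlinear estimation thus bring no gain for any $X$. Evaluating the formula at $\Sigma_0$ shows that Theorem 2 cannot be improved.

**Theorem 4.** (i) For $C=I_J$ and all $1\le J\le n<N$,
$$\sup_X\frac{R_n(X,I_J)}{\operatorname{tr}\{(X^\top X)^{-1}\}}=\sup_X\frac{R_n^{\mathrm u}(X,I_J)}{\operatorname{tr}\{(X^\top X)^{-1}\}}=\frac{N-n}{(N-J)(n-J+1)} .$$

(ii) For $C=(X^\top X)^{1/2}$ and every $X$ whose leverages $H_{ii}$ are all equal,
$$\frac{N-n}{N-J}\cdot\frac Jn\le R_n\le R_n^{\mathrm u}\le\frac{N-n}{N-J}\cdot\frac{J}{n-J+1}.$$

(iii) For all $J\le n$, there are $N$ and $X$ such that, with $C=(X^\top X)^{1/2}$, we have $R_n\ge J/\{8(n-J+1)\}$. When $n=J$, there are $N$ and $X$ with $R_n=J$.

Part (i) gives the exact worst-case value of the minimax design problem and shows that unbiasedness does not increase it. Parts (ii) and (iii) concern prediction. The bound $\kappa J$ is exact at $n=J$ and asymptotically exact as $n/J\to\infty$, and the worst-case risk over $N$ and $X$ has order $J/(n-J+1)$ at every sample size.

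**Example 5.** In a $2^K$ factorial experiment, let the units be the $N=2^K$ treatment combinations. Let $X$ contain the $\pm1$ columns of any $J$ effects of interest. The leverages are equal, and $\mathrm{RSS}/N$ is the sum of squares of the omitted coefficients. For any number of runs $n\ge J$, Theorem 2 gives a random fraction that estimates the $J$ effects without bias, whatever the omitted interactions. By Theorem 4(ii), its risk is within a factor $n/(n-J+1)$ of minimax.

### 4.3 Computation

**Theorem 5.** For $0<\epsilon<1$, a deterministic algorithm lists the support and probabilities of an unbiased linear strategy with risk at most $(1+\epsilon)\kappa\phi$. It uses a number of real arithmetic operations, comparisons and symmetric eigendecompositions that is polynomial in $N$ and $1/\epsilon$.

The algorithm alternates between two steps. It chooses a working covariance that emphasizes the residual directions in which the current mixture performs poorly. It then replaces the corresponding $\Sigma$-design by a design on at most $JN+2$ samples that retains unbiasedness and the bound on the average loss.

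## 5. Extension to infinite populations

Let $(x,y)\in\mathbb R^J\times\mathbb R$ have finite second moments, with $\Phi=E(xx^\top)$ nonsingular. Define $\beta=\Phi^{-1}E(xy)$ and $\sigma^2=E(y-x^\top\beta)^2$. As in Dereziński et al. (2022), the experimenter knows the law of $x$, selects $n$ values of $x$, and observes at each an independent response from the unknown conditional law of $y$.

**Theorem 6.** For every $C$, $n\ge J$ and $\epsilon>0$, there are a design of size $n$ and a linear estimator such that, for every conditional law of $y$ with $E(y^2)<\infty$,
$$E(\hat\tau)=C\beta,\qquad E\|\hat\tau-C\beta\|^2\le(1+\epsilon)\frac{\operatorname{tr}(C\Phi^{-1}C^\top)}{n-J+1}\,\sigma^2 .$$

**Corollary 2.** Let $\mu$ be a probability measure, and let $\Pi$ be the orthogonal projection onto a $J$-dimensional subspace $\mathcal V$ of $L_2(\mu)$. Fix $n\ge J$ and $\epsilon>0$.

(i) There is a linear reconstruction $\hat f\in\mathcal V$ from $n$ random function values such that, for all $f\in L_2(\mu)$,
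$$E(\hat f)=\Pi f,\qquad E\|f-\hat f\|_{L_2}^2\le(1+\epsilon)\frac{n+1}{n-J+1}\|f-\Pi f\|_{L_2}^2 .$$

(ii) If $\mathcal V$ contains the constants, there is an unbiased $n$-point quadrature rule with variance at most $(1+\epsilon)\|f-\Pi f\|_{L_2}^2/(n-J+1)$ for all $f\in L_2(\mu)$.

Part (i) replaces the quadratic dependence on $J/(n-J+1)$ in the oversampling bound of Chkifa and Dolbeault (2024) by a linear one. Part (ii) extends the rule of Ermakov and Zolotukhin (1960) from $n=J$ to all $n\ge J$.

## 6. Discussion

In the worst case over $X$, dropping the linear model costs nothing in mean squared error, provided that the design and the estimator are chosen together. Unbiasedness comes from restricting only the nuisance coefficients, and precision comes from randomizing the restrictions.

Three limitations remain. First, for the prediction loss with $n$ a fixed multiple of $J$, we have identified the worst-case risk only up to a constant factor. Second, our strategy depends on $C$, and the algorithm has a high polynomial cost in an exact-arithmetic model. Third, we have addressed only point estimation. Variance estimation and confidence intervals under these designs require further work.

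# Supplementary Material

Section S1 proves the results on restricted least squares. Section S2 proves the minimax results. Section S3 gives the algorithm. Section S4 treats infinite populations.

Throughout, let $\nu=N-J$ and $m=n-J+1$. Replacing $(X,C)$ by $(X\Gamma,C\Gamma)$ for a nonsingular $\Gamma$ leaves $\tau$, $\phi$, $H$ and every $\Sigma$-design unchanged, and replaces $A_S$ by $\Gamma^{-1}A_S$. We may therefore assume $X^\top X=I_J$ whenever convenient.

## S1. Proof of the results on restricted least squares

### S1.1 A determinant identity

Fix $\Sigma=WW^\top$. Let $e_k$ be the $k$th elementary symmetric polynomial in its $\nu$ positive eigenvalues. For $N\times r$ matrices $F$ and $F'$ with $r\in\{J-1,J\}$, define
$$d_S(F,F')=(-1)^r\det\begin{pmatrix}\Sigma_{SS}&F'_S\\F_S^\top&0\end{pmatrix}.$$
Lemma S1 is a bilinear version of the generalized Cauchy–Binet formula in Tremblay et al. (2023).

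**Lemma S1.** (i) $d_S(F,F')=\sum_{|T|=n-r}\det(F_S,W_{ST})\det(F'_S,W_{ST})$. In particular, $d_S(F,F)\ge0$.

(ii) If $W^\top F=0$, then $\sum_Sd_S(F,F')=\det(F^\top F')\,e_{n-r}$.

*Proof.* Replace the zero block by $-t^{-1}I_r$ and take its Schur complement. This gives
$$d_S(F,F')=\lim_{t\to\infty}t^{-r}\det(\Sigma_{SS}+tF'_SF_S^\top)=\lim_{t\to\infty}t^{-r}\det\{(tF'_S,W_S)(F_S,W_S)^\top\}.$$
In the Cauchy–Binet expansion, only the terms that use all of the first $r$ columns survive. This proves (i).

For (ii), fix $T$ and let $\tilde W$ consist of the columns of $W$ in $T$. The Cauchy–Binet formula and $F^\top\tilde W=0$ give
$$\sum_S\det(F_S,\tilde W_S)\det(F'_S,\tilde W_S)=\det\begin{pmatrix}F^\top F'&0\\\tilde W^\top F'&\tilde W^\top\tilde W\end{pmatrix}=\det(F^\top F')\det(\tilde W^\top\tilde W).$$
The principal minors of $W^\top W$ of order $n-r$ sum to $e_{n-r}$. ∎

### S1.2 Numeric and design-based properties

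Let $X^{[j]}$ be $X$ with its $j$th column replaced by $Y$. Let $X^{-j}$ be $X$ with its $j$th column deleted.

*Proof of Lemma 1.* The problem in Definition 3 is feasible by (1). Its Lagrange conditions are $g=W_S^\top\alpha$ and
$$D_S\begin{pmatrix}\alpha\\b\end{pmatrix}=\begin{pmatrix}Y_S\\0\end{pmatrix},\qquad D_S=\begin{pmatrix}\Sigma_{SS}&X_S\\X_S^\top&0\end{pmatrix}. \tag{S1}$$
Add $X_S(X^\top X)^{-1}$ times the second block row to the first. This turns $\Sigma_{SS}$ into $V_{SS}$ and changes neither the determinant nor the right-hand side. Taking the Schur complement of $V_{SS}$ shows that, for every $S$,
$$w(S)=d_S(X,X). \tag{S2}$$
When $X_S$ has rank $J$, eliminating $\alpha$ gives $b=G_S^{-1}X_S^\top V_{SS}^{-1}Y_S$. Hence $A_SX=I_J$, $A_SVA_S^\top=G_S^{-1}$ and $A_SHA_S^\top=(X^\top X)^{-1}$. This proves (i).

Cramer's rule in (S1) gives
$$w(S)\,\hat\beta_{S,j}=d_S(X,X^{[j]}). \tag{S3}$$
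It also gives $\hat\beta_{S,T,j}=\det(X^{[j]}_S,W_{ST})/\det(X_S,W_{ST})$. Applying Lemma S1(i) to (S2) and (S3) proves (ii). ∎

For Example 4, a row operation of the same kind turns $\Sigma_{SS}$ into $I_n/\nu$, which yields the stated estimator and weights, and hence (3).

*Proof of Theorem 1.* By (S2) and Lemma S1(ii), $\sum_Sw(S)=\det(X^\top X)\,e_{n-J}>0$.

**Unbiasedness.** If $w(S)=0$, the rows of $X_S^\top$ are linearly dependent, so $d_S(X,X^{[j]})=0$. We may therefore sum the right-hand side of (S3) over all $S$. Lemma S1(ii) gives
$$E(\hat\beta_{S,j})=\frac{\det(X^\top X^{[j]})\,e_{n-J}}{\det(X^\top X)\,e_{n-J}}=\beta_j,$$
where the last step is Cramer's rule for the normal equations.

**Average error.** Assume $X^\top X=I_J$ and $w(S)>0$. Let $(\alpha^\top,b^\top)^\top$ be column $n+j$ of $D_S^{-1}$. Since $D_S$ is symmetric, $\alpha^\top$ is the $j$th row of $A_S$ restricted to $S$. Also, $\Sigma_{SS}\alpha=-X_Sb$, and $X_S^\top\alpha$ is the $j$th coordinate vector. The cofactor formula for $D_S^{-1}$ gives
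$$\{\Omega_S(\Sigma)\}_{jj}=\alpha^\top\Sigma_{SS}\alpha=-b_j=\frac{d_S(X^{-j},X^{-j})}{w(S)}. \tag{S4}$$
The numerator is nonnegative for all $S$, including those with $w(S)=0$. Lemma S1(ii) with $r=J-1$ therefore gives
$$E\{\Omega_S(\Sigma)\}_{jj}\le e_m/e_{m-1}.$$
We may rotate the columns of $X$ by any orthogonal matrix, so $E\{\Omega_S(\Sigma)\}\preceq(e_m/e_{m-1})I_J$.

Finally, Newton's inequalities state that $\bar e_k=e_k/\binom\nu k$ is log-concave in $k$. Hence $\bar e_m/\bar e_{m-1}\le\bar e_1/\bar e_0=1/\nu$, and
$$\frac{e_m}{e_{m-1}}\le\frac{\nu-m+1}{m\nu}=\kappa. \qquad ∎$$

## S2. Proof of the results on the minimax risk

### S2.1 Lemmas

Let $U$ be an $N\times\nu$ matrix with orthonormal columns and $U^\top X=0$. A linear strategy has $\hat\tau-\tau=LU(U^\top Y)$, and $\|U^\top Y\|^2=\mathrm{RSS}$. Its risk is therefore the largest eigenvalue of its *error matrix*
$$M=E(U^\top L^\top LU).$$
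Mixing linear strategies averages their error matrices and preserves unbiasedness.

The working covariances are the matrices $\Sigma=U\Lambda U^\top$ with $\Lambda$ positive definite of trace one. If $L=CA_S$ is computed from this $\Sigma$, then under any distribution of $S$,
$$\operatorname{tr}(\Lambda M)=E\operatorname{tr}\{C\,\Omega_S(\Sigma)\,C^\top\}. \tag{S5}$$

Lemma S2 turns average bounds into a uniform bound. Its proof is the approachability argument of Blackwell (1956).

**Lemma S2.** Let $c>0$. Suppose that for every positive definite $\nu\times\nu$ matrix $\Lambda$ of trace one, we are given $M(\Lambda)\succeq0$ with $\operatorname{tr}\{\Lambda M(\Lambda)\}\le c$. Let $0<\delta\le1/2$ and $K=\lceil4\nu^2/\delta^4\rceil$. The recursion below produces $\Lambda_1,\dots,\Lambda_K$ with
$$K^{-1}\sum_{k=1}^KM(\Lambda_k)\preceq(1+3\delta)\,c\,I_\nu .$$

*Proof.* Write $B^+$ for the positive part of a symmetric matrix $B$. Set $c'=c/(1-\delta)$ and $B_0=0$. At step $k$, let $\Lambda_k'=B_{k-1}^+/\operatorname{tr}(B_{k-1}^+)$, or $\Lambda'_k=I_\nu/\nu$ if $B_{k-1}^+=0$. Define
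$$\Lambda_k=(1-\delta)\Lambda_k'+\delta I_\nu/\nu,\qquad \Delta_k=M(\Lambda_k)-c'I_\nu,\qquad B_k=B_{k-1}+\Delta_k .$$
The hypothesis gives $\operatorname{tr}\{\Lambda'_kM(\Lambda_k)\}\le c'$ and $\operatorname{tr}\{M(\Lambda_k)\}\le c\nu/\delta$. Hence
$$\operatorname{tr}(B_{k-1}^+\Delta_k)\le0,\qquad\|\Delta_k\|\le c\nu/\delta+c'\sqrt\nu\le2c\nu/\delta .$$
The norm $\|B_k^+\|$ is the distance from $B_k$ to the negative semi-definite cone, which contains $B_{k-1}-B_{k-1}^+$. Therefore
$$\|B_k^+\|^2\le\|B_{k-1}^++\Delta_k\|^2\le\|B_{k-1}^+\|^2+(2c\nu/\delta)^2 .$$
The largest eigenvalue of $B_K/K$ is thus at most $2c\nu/(\delta\sqrt K)\le c\delta$. The result follows from $c'\le(1+2\delta)c$. ∎

**Lemma S3.** If a sequence of linear strategies has risks with limit superior at most $c<\infty$, then some linear strategy has risk at most $c$. It can be taken to be unbiased if all members of the sequence are.

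*Proof.* Replacing $L$ by $L_S=E(L\mid S)$ preserves $E(L)$ and, by Jensen's inequality, does not increase the risk. Let $p_S$ be the probability of $S$. Put $F_S=p_S^{1/2}L_S$, with $F_S=0$ if $p_S=0$. Then
$$F_SX=p_S^{1/2}C,\qquad M=\sum_SU^\top F_S^\top F_SU,\qquad E(L)=\sum_Sp_S^{1/2}F_S .$$
The first two identities show that the $F_S$ are bounded along the sequence. Pass to a subsequence on which all $p_S$ and $F_S$ converge. In the limit, set $L_S=p_S^{-1/2}F_S$ whenever $p_S>0$. The resulting strategy is linear, and its $E(L)$ is the limit of the previous ones. Its error matrix is at most the limit of the previous ones, because the omitted terms with $p_S=0$ are positive semi-definite. ∎

### S2.2 Upper and lower bounds

*Proof of Theorem 2.* Given $\Lambda$, use the $\Sigma$-design with $\Sigma=U\Lambda U^\top$ and $L=CA_S$. This strategy is unbiased by Theorem 1(i). By (S5) and Theorem 1(ii), its error matrix satisfies $\operatorname{tr}\{\Lambda M(\Lambda)\}\le\kappa\phi$. Lemma S2 gives an unbiased mixture with risk at most $(1+3\delta)\kappa\phi$. Let $\delta\to0$ and apply Lemma S3. ∎

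*Proof of Theorem 3.* Let $c_*$ denote the supremum in the statement. It is finite by Theorem 1(ii).

**Upper bound.** Given $\Lambda$, select with probability one the sample that attains the minimum for $\Sigma=U\Lambda U^\top$, and use $L=CA_S$. By (S5), Lemma S2 applies with any $c>c_*$. Lemma S3 then gives a linear strategy with risk at most $c_*$.

**Lower bound.** Assume $X^\top X=I_J$. Take any strategy with finite risk $r$. By adding unused observations, we may assume that it observes a set $\hat S$ of exactly $n$ units. Fix $\Sigma$ and $t>0$, and draw $Y\sim\mathcal N(0,V+tH)$ independently of the randomization. Then $E(\mathrm{RSS})=\operatorname{tr}(\Sigma)=1$, so $E\|\hat\tau-\tau\|^2\le r$.

The vector $\beta=X^\top Y$ has covariance $(1+t)I_J$, and its covariance with $Y_S$ is $(1+t)X_S^\top$. Since
$$X_S^\top(V_{SS}+tX_SX_S^\top)^{-1}X_S=G_S(I_J+tG_S)^{-1},$$
the conditional covariance of $\beta$ given $Y_S$ is the nonrandom matrix
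$$\Omega_{S,t}=(1+t)(I_J-G_S)(I_J+tG_S)^{-1}.$$
Given the randomization, both the event $\{\hat S=S\}$ and the value of $\hat\tau$ on that event are determined by $Y_S$. Hence
$$r\ge\sum_S\mathbb P(\hat S=S)\operatorname{tr}(C\,\Omega_{S,t}C^\top)\ge\min_S\operatorname{tr}(C\,\Omega_{S,t}C^\top).$$
Now let $t\to\infty$. If $X_S$ has rank $J$, then $\Omega_{S,t}\to G_S^{-1}-I_J=\Omega_S(\Sigma)$. Otherwise $\Omega_{S,t}$ has the eigenvalue $1+t$, and the trace diverges because $C$ is nonsingular. Taking the supremum over $\Sigma$ gives $r\ge c_*$. ∎

*Proof of Theorem 4.* The upper bounds follow from Theorem 2. For the lower bounds, Theorem 3 and (3) give
$$R_n\ge\frac1\nu\Big[\min_{S:\ \operatorname{rank}(X_S)=J}\operatorname{tr}\{C(X_S^\top X_S)^{-1}C^\top\}-\phi\Big]. \tag{S6}$$

**Part (i).** Take the block diagonal matrix $X=\operatorname{diag}(aI_{J-1},1_{\nu+1})$ with $a>0$. A sample of full rank consists of the first $J-1$ units and $m$ others. By (S6),
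$$R_n\ge\frac1\nu\Big(\frac1m-\frac1{\nu+1}\Big)=\frac{\kappa}{\nu+1},\qquad\text{whereas}\qquad\phi=\frac{J-1}{a^2}+\frac1{\nu+1}.$$
Let $a\to\infty$.

**Part (ii).** The prediction risk depends on $X$ only through its column space, so assume $X^\top X=C=I_J$. Equal leverages give $\operatorname{tr}(X_S^\top X_S)=nJ/N$. The Cauchy–Schwarz inequality gives $\operatorname{tr}\{(X_S^\top X_S)^{-1}\}\ge JN/n$. Substitute this in (S6).

**Part (iii).** Let $q=2m-1$. First suppose $q\le J$, and put $h=\lfloor J/q\rfloor$. Let $F$ be an $(h+1)\times h$ matrix with orthonormal columns orthogonal to $1_{h+1}$. Take $X$ block diagonal with $q$ copies of $F$ and one copy of $I_{J-qh}$. Then $X^\top X=I_J$, $\nu=q$ and $N-n=m$.

A sample of full rank omits one row from each of $m$ different copies of $F$. Each row $u^\top$ of $F$ has $\|u\|^2=h/(h+1)$. Omitting it increases the trace of the inverse Gram matrix by $\|u\|^2/(1-\|u\|^2)=h$. Thus (S6) gives
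$$R_n\ge\frac{mh}{q}\ge\frac h2\ge\frac{J}{4q}\ge\frac J{8m}.$$
When $n=J$, we have $m=q=1$ and $h=J$, so the first inequality matches the upper bound $\kappa J=J$.

Now suppose $q>J$, so that $n\le3m$. Take $X$ block diagonal with $J$ copies of $1_{2n}$. Then $N\ge2n$, and part (ii) gives $R_n\ge J/(2n)\ge J/(6m)$. ∎

## S3. Proof of the result on computation

*Proof of Theorem 5.* Change coordinates so that $X^\top X=I_J$ and $C^\top C=\operatorname{diag}(c_1,\dots,c_J)$. Then $\phi=\sum_jc_j$. Given $\Sigma$, we will compute a distribution on at most $JN+2$ samples of full rank under which
$$E(A_S)=X^\top,\qquad E\operatorname{tr}\{C\,\Omega_S(\Sigma)\,C^\top\}\le\kappa\phi. \tag{S7}$$
Its error matrix can be evaluated directly. Running the recursion of Lemma S2 with $\delta=\epsilon/3$ then proves the theorem. The construction follows the recombination idea of Litterer and Lyons (2012).

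**Quantities to preserve.** Let $B(S)$ be the $J\times N$ matrix whose $(j,i)$ entry is $d_S(X,X^{[j]})$, evaluated with $Y$ equal to the $i$th coordinate vector. Let $v(S)=\sum_jc_jd_S(X^{-j},X^{-j})\ge0$. If $w(S)>0$, then (S3) and (S4) give
$$B(S)=w(S)A_S,\qquad v(S)=w(S)\operatorname{tr}\{C\,\Omega_S(\Sigma)\,C^\top\}.$$
If $w(S)=0$, then $B(S)=0$. Put $\psi(S)=(w(S),B(S),v(S))\in\mathbb R^{JN+2}$. For $0\le k\le N$ and $P\subseteq[k]$, define
$$\psi_k(P)=\sum_{S:\ S\cap[k]=P}\psi(S).$$
Lemma S1(ii) gives $\psi_0(\emptyset)=(e_{m-1},\ e_{m-1}X^\top,\ e_m\phi)$.

**Evaluation.** Let $D_0$ and $D_1$ be the $N\times N$ diagonal matrices with entries $1(i\notin P)$ and $1(i\in P\text{ or }i>k)$. Expand
$$(-1)^r\det\begin{pmatrix}D_0+sD_1\Sigma&sD_1F'\\F^\top&0\end{pmatrix}$$
by multilinearity in its first $N$ rows. The coefficient of $s^n$ is $\sum_{S:\,S\cap[k]=P}d_S(F,F')$. This polynomial has degree at most $N$, so interpolation computes each $\psi_k(P)$ in polynomial time.

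**Recombination.** For $k=0,\dots,N$, maintain a representation
$$\psi_0(\emptyset)=\sum_Pa_P\,\psi_k(P),\qquad a_P\ge0,$$
with at most $JN+2$ terms. To pass from $k$ to $k+1$, first split each term by
$$\psi_k(P)=\psi_{k+1}(P)+\psi_{k+1}(P\cup\{k+1\}).$$
Then, while the vectors in use are linearly dependent, move the coefficients along a linear dependence until one of them first reaches zero. This is the usual proof of Carathéodory's theorem, and it needs only Gaussian elimination.

At $k=N$, we obtain $\psi_0(\emptyset)=\sum_Sa_S\psi(S)$ with at most $JN+2$ terms. Assign probability $a_Sw(S)/e_{m-1}$ to $S$. The first coordinate shows that these probabilities sum to one. The middle coordinates give $E(A_S)=X^\top$. Since $v(S)\ge0$, the last coordinate bounds the second expectation in (S7) by $\phi\,e_m/e_{m-1}\le\kappa\phi$. ∎

## S4. Proof of the results on infinite populations

Write $(N)_r=N(N-1)\cdots(N-r+1)$. For independent copies $(a_i,b_i)$ of a pair of square-integrable $r$-vectors,
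$$E\det\Big(\sum_{i=1}^Na_ib_i^\top\Big)=(N)_r\det E(a_1b_1^\top). \tag{S8}$$
To see this, expand the determinant by multilinearity in its columns. Terms that repeat an index vanish, and each of the other $(N)_r$ terms has independent columns.

*Proof of Theorem 6.* Assume $\Phi=I_J$, and put $\phi=\|C\|^2$. We first draw a large pool by the volume-rescaled sampling of Dereziński et al. (2022), and then subsample it. All constants in $O(\cdot)$ below depend only on $J$.

**The pool.** Let $\rho(x)=(1+\|x\|^2/J)/2$. Let $E_0$ denote expectation when $(x_i,y_i)_{i=1}^N$ are independent, each with density $\rho(x)$ relative to the law of $(x,y)$. Define
$$v_i=\frac{x_i}{\sqrt{\rho(x_i)}},\qquad z_i=\frac{y_i}{\sqrt{\rho(x_i)}},\qquad \eta_i=z_i-v_i^\top\beta,\qquad G=\sum_{i=1}^Nv_iv_i^\top .$$
Then $\|v_i\|^2\le2J$, $E_0(v_iv_i^\top)=I_J$, $E_0(v_i\eta_i)=0$ and $E_0(\eta_i^2)=\sigma^2$.

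Draw the pool with density $\det(G)/(N)_J$ relative to this product law. It is a probability density by (S8), and it involves only the $x_i$. Let $\tilde\beta=G^{-1}\sum_iv_iz_i$.

By Cramer's rule, $\det(G)\tilde\beta_j=\det(\sum_iv_ib_i^\top)$, where $b_i$ is $v_i$ with its $j$th entry replaced by $z_i$. The right-hand side vanishes when $G$ is singular. Hence (S8) gives $E(\tilde\beta)=\beta$.

**Error of the pool.** Put $s=\sum_iv_i\eta_i$, so that $\tilde\beta-\beta=G^{-1}s$ and $E_0\|s\|^2\le2JN\sigma^2$. The entries of $G$ are $O(N)$, and those of its adjugate are $O(N^{J-1})$. On the event $\mathcal E=\{G\succeq(N/2)I_J\}$,
$$\det(G)\|G^{-1}s\|^2\le O(N^{J-2})\|s\|^2 .$$
Off $\mathcal E$, for nonsingular $G$, the inequality $s^\top G^{-1}s\le\sum_i\eta_i^2$ gives
$$\det(G)\|G^{-1}s\|^2\le\operatorname{tr}(\operatorname{adj}G)\sum_i\eta_i^2\le O(N^{J-1})\sum_i\eta_i^2 .$$
Let $G'=G-v_1v_1^\top$, which is independent of $\eta_1$ under $E_0$. Failure of $\mathcal E$ implies $\|G'-(N-1)I_J\|\ge N/2-1$. By Chebyshev's inequality, the latter event has probability $O(1/N)$. Thus $E_0\{\eta_1^2\,1(\mathcal E^c)\}\le O(1/N)\sigma^2$. Combining the two cases and dividing by $(N)_J$ gives
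$$E\|C(\tilde\beta-\beta)\|^2\le O(1/N)\,\phi\sigma^2. \tag{S9}$$

**The subsample.** Apply Theorem 5 with tolerance $\delta\in(0,1)$ to the finite population $(v_i,z_i)_{i=1}^N$. With fixed conventions for eigenvectors and ties, the algorithm is a measurable function of the $x_i$. Only $n$ responses are observed. Given the pool, $\hat\tau$ has mean $C\tilde\beta$ and mean squared error at most
$$\frac{1+\delta}{m}\operatorname{tr}(CG^{-1}C^\top)\sum_i\eta_i^2 ,$$
because $\kappa\le1/m$ and the residual sum of squares of the pool is at most $\sum_i\eta_i^2$. By symmetry,
$$E\Big\{\operatorname{tr}(CG^{-1}C^\top)\sum_i\eta_i^2\Big\}\le\frac N{(N)_J}E_0\big[\eta_1^2\operatorname{tr}\{C(\operatorname{adj}G)C^\top\}\big].$$
The entries of $\operatorname{adj}G-\operatorname{adj}G'$ are $O(N^{J-2})$. Applying (S8) to each cofactor gives $E_0(\operatorname{adj}G')=(N-1)_{J-1}I_J$. The last display is therefore at most $\{1+O(1/N)\}\phi\sigma^2$.

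Conditional unbiasedness and (S9) now give $E(\hat\tau)=C\beta$ and
$$E\|\hat\tau-C\beta\|^2\le\Big\{\frac{1+\delta}{m}+O(1/N)\Big\}\phi\sigma^2 .$$
Choose $\delta$ small and $N$ large, depending only on $(J,n,\epsilon)$. ∎

*Proof of Corollary 2.* Let $x$ be an orthonormal basis of $\mathcal V$ evaluated at a point drawn from $\mu$, and let $y$ be the value of $f$ at that point. Draw the pool above on the domain of $\mu$, with the same densities. Then $\Phi=I_J$ and $\sigma^2=\|f-\Pi f\|_{L_2}^2$.

For (i), take $C=I_J$ and use $\|f-\hat f\|_{L_2}^2=\sigma^2+\|\hat\beta-\beta\|^2$. For (ii), let the first basis function be the constant one and take $C=(1,0,\dots,0)$. Then $C\beta=\int f\,d\mu$ and $\operatorname{tr}(C\Phi^{-1}C^\top)=1$. ∎
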